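# No logarithm can be saved: the minimax rate for estimating optimal transport costs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $d\ge3$, the minimax risk of estimating the Wasserstein distance $W_1(P,Q)$ from $n$ samples on $[0,1]^d$ was known to lie between $(n\log n)^{-1/d}$ and $n^{-1/d}$. We prove that its order is exactly $n^{-1/d}$. More generally, the minimax rate for $W_p^p$ is $n^{-\min(p,2)/d}$ whenever $d>2\min(p,2)$, so the plug-in estimator is rate-optimal. We also find the exact rate for $W_1$ over $L^1$-Sobolev classes, and show that no power of $\log n$ can be gained for any distance $W_p$. The proof builds a Euclidean transport problem that decodes a recursively shared secret.

## 1. Introduction

Singh, Sriperumbudur and Póczos [1] study the estimation of Hilbertian distances between distributions, including $L^2$-Sobolev distances. These can typically be estimated polynomially faster than the distributions themselves. They leave open non-Hilbert Sobolev norms and non-quadratic functionals. The most prominent example is $W_1$, which is the $L^1$-Sobolev norm of order $-1$ of $P-Q$.

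For finite measures of equal mass and $p\ge 1$, let $W_p^p(P,Q)$ be the minimum of $\int|x-y|^p\,d\pi$ over couplings $\pi$, where $|\cdot|$ is the Euclidean norm. Put
$$\mathcal R_n(T)=\inf_{\hat T}\sup_{P,Q}\mathbb E|\hat T-T(P,Q)|,\qquad \alpha=\min(p,2).$$
Here $P,Q$ range over probability measures on $[0,1]^d$, and $\hat T$ uses $n$ independent samples from each.

### Previous results

The plug-in estimator gives
$$\mathcal R_n(W_p^p)\lesssim n^{-\alpha/d}\quad(d>2\alpha),\qquad \mathcal R_n(W_p)\lesssim n^{-1/d}\quad(d>2p).\tag{1}$$
The first bound is due to Dudley [2] for $p=1$, Chizat et al. [3] for $p=2$, Manole and Niles-Weed [4] for $d\ge5$, and Hundrieser, Staudt and Munk [5, §3] in general. For the second, see Fournier and Guillin [6].

The best lower bounds were $(n\log n)^{-1/d}$ for $W_p$, by Niles-Weed and Rigollet [7], and $(n\log n)^{-\alpha/d}$ for $W_p^p$, by Manole and Niles-Weed [4]. Liang [8] determined the rate for $W_1$ over Hölder classes up to a factor $\log\log n/\log n$. The logarithmic gap persists in the November 2026 work of Kato and Wang [9].

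Niles-Weed and Rigollet call closing this gap "an interesting and fundamental question". Their logarithm comes from a reduction to estimating total variation distance, a problem in which one really can beat the plug-in estimator by a logarithm [10].

### New results

**Theorem 1.** Let $p\ge1$ and $d>2\alpha$. Then $\mathcal R_n(W_p^p)\asymp n^{-\alpha/d}$. In particular,
$$\mathcal R_n(W_1)\asymp n^{-1/d}\quad(d\ge3),\qquad \mathcal R_n(W_2^2)\asymp n^{-2/d}\quad(d\ge5).$$

The next result is an $L^1$ counterpart of the Sobolev problem in [1].

**Theorem 2.** Let $d\ge3$ and let $\beta\ge1$ be an integer. Restrict $P,Q$ to densities $g\ge\frac12$ on $[0,1]^d$ with $\sum_{|\kappa|\le\beta}\|\partial^\kappa g\|_{L^1}\le2$. The minimax risk for $W_1(P,Q)$ is then of order $n^{-(\beta+1)/(2\beta+d)}$.

**Theorem 3.** Let $d\ge3$, $p>1$ and $\varepsilon>0$. Then $\mathcal R_n(W_p)\gtrsim n^{-1/d}(\log n)^{-\varepsilon}$.

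Thus $(n\log n)^{-1/d}$ is not the minimax rate for any $p$. All three lower bounds hold even when $Q$ is known. We do not determine whether the remaining factor $(\log n)^{o(1)}$ in Theorem 3 is necessary, and Theorem 2 does not cover the smaller Hölder classes.

Throughout, $n$ is sufficiently large. Constants $c,C>0$ may depend on $d,p,\beta,\varepsilon$, but never on $n$.

### Idea of the proof

We hide a state at the root of a tree with about $n$ leaves, by applying Shamir's secret sharing [11] recursively. Secret sharing on trees also appears in Mossel and Peres [12]. Observing a small constant fraction of the leaves reveals almost nothing about the root (Section 4).

We then build a fixed flow network whose optimal cost changes by a constant per leaf when the root state changes. The tool is an averaging lemma, which forces every dual potential to behave like a mixture of codewords (Section 2). Finally, we draw the network in $\mathbb R^d$ as a transport problem (Section 3). Over the levels of the tree, the losses in cost and volume and the added mass are all summable. This is why no logarithm is lost.

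## 2. Networks and switchboards

A *network* is a finite directed graph whose edges $e=(u,v)$ have costs $\gamma_e\in\mathbb R$ and capacities $w_e>0$. Let $\theta$ be a signed measure on the nodes, called the *supply*. A *flow for $\theta$* is a vector $0\le j_e\le w_e$ with $\sum_ej_e(\delta_u-\delta_v)=\theta$. Its cost is $\gamma(j)=\sum_e\gamma_ej_e$.

The dual objective at a *potential* $f$, a real function on the nodes, is
$$\Psi_\theta(f)=\langle f,\theta\rangle-\sum_{e=(u,v)}w_e\,\big(f(u)-f(v)-\gamma_e\big)_+ .$$
Linear programming duality gives $\min\gamma(j)=\max\Psi_\theta(f)$. An infinite capacity corresponds to the constraint $f(u)-f(v)\le\gamma_e$.

### Switchboards

The data of a switchboard are:

- finite sets $\Omega$ and $I$;
- maps $\phi_i:\Omega\to[-1,1]^a$ for $i\in I$, and $\phi_*:\Omega\to[-1,1]^{a'}$;
- positive integers $L,L',B$ with $L\le B$, and a unit $V>0$.

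Let $R=|I|a+a'$, and concatenate the maps into $\Phi:\Omega\to[-1,1]^R$. Write $\iota_i,\iota_*$ for the inclusions of the corresponding groups of coordinates into $\mathbb R^R$. Set
$$X=\{0,\dots,B-1\}^{|I|a}\times\{0,\dots,BL'-1\}^{a'}.$$

The nodes form disjoint *ports*, and each node $u$ has a label $z_u\in\mathbb Z^R$.

- For each $(i,x)\in I\times X$ there are equally many *input ports* of type $(i,x)$. Each is a copy of $\{0,\dots,L\}^a$, in which node $y$ has label $x+\iota_iy$.
- There is one *output port*. It is a copy of $\{0,\dots,L'\}^{a'}$, in which node $y$ has label $B\iota_*y$.

The *switchboard* is the complete directed graph on these nodes, with costs
$$\gamma_{uv}=V\max_{\omega\in\Omega}\langle z_u-z_v,\Phi(\omega)\rangle,\qquad\text{so that}\quad |\gamma_{uv}|\le2RBL'V.\tag{2}$$
Call $f$ *admissible* if $f(u)-f(v)\le\gamma_{uv}$ for all $u,v$. For each $\omega$, the potential
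$$f^\omega(u)=V\langle z_u,\Phi(\omega)\rangle$$
is admissible.

**Lemma 4.** Give a switchboard infinite capacities, and let $\theta$ have total mass zero. There is an optimal flow for $\theta$ carrying at most $\|\theta\|_1/2$ on each edge. Its cost is $\max\{\langle f,\theta\rangle:f\text{ admissible}\}$.

*Proof.* The costs satisfy the triangle inequality, and cycles have nonnegative cost. Decompose an optimal flow into paths and cycles, delete the cycles, and replace each path by a single edge. The formula for the cost is duality. ∎

The *slope* of $f$ on a port $\{0,\dots,L\}^a$ is the vector with coordinates
$$(\nabla f)_k=\operatorname*{avg}_{y\in\{0,\dots,L-1\}^a}\big[f(y+\mathbf e_k)-f(y)\big].$$
Let $\nabla_*f$ be the slope on the output port. Let $\nabla_if$ be the average slope over the input ports of types $(i,x)$, $x\in X$.

**Lemma 5 (averaging).** For every admissible $f$ there is a probability measure $\pi$ on $\Omega$ such that
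$$\Big\|\frac{\nabla_if}V-\mathbb E_\pi\phi_i\Big\|_\infty\le\frac{2RL}B\quad(i\in I),\qquad \Big\|\frac{\nabla_*f}{BV}-\mathbb E_\pi\phi_*\Big\|_\infty\le\frac{2R}{L'}.$$

*Proof.* We may take $V=1$. On $\mathbb R^R$ define
$$F(z)=\min_v\Big\{f(v)+\max_\omega\langle z-z_v,\Phi(\omega)\rangle\Big\}.$$
Admissibility gives $F(z_u)=f(u)$. The function $F$ is continuous and piecewise affine, with gradient in $\Phi(\Omega)$ almost everywhere. In particular it is 1-Lipschitz for the $\ell^1$ norm.

Let $z$ be uniform on $[0,B]^{|I|a}\times[0,BL']^{a'}$. The expected gradient $g$ of $F$ at $z$ equals $\mathbb E_\pi\Phi$ for some $\pi$. Write $z^{k\to t}$ for $z$ with coordinate $k$ replaced by $t$.

If coordinate $k$ belongs to group $i$, then
$$g_k=B^{-1}\,\mathbb E\big[F(z^{k\to B})-F(z^{k\to0})\big].$$
Replacing $z$ by $\lfloor z\rfloor$ changes this by at most $2R/B$. By telescoping, the result is $\operatorname{avg}_{x\in X}[F(x+\mathbf e_k)-F(x)]$.

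Translating $X$ by $\iota_iy$, with $y\in\{0,\dots,L-1\}^a$, replaces at most a fraction $R(L-1)/B$ of its points. The summands are bounded by 1, so the average changes by at most $2R(L-1)/B$. Averaging over $y$ proves the first bound.

If $k$ belongs to the last group, then
$$g_k=(BL')^{-1}\,\mathbb E\big[F(z^{k\to BL'})-F(z^{k\to0})\big].$$
Replacing $z$ by $B\lfloor z/B\rfloor$ changes this by at most $2R/L'$ and gives the corresponding coordinate of $\nabla_*f/B$. ∎

## 3. From hierarchical networks to Euclidean transport

Let $d\ge3$. Fix even integers $2\le K_1\le K_2\le\cdots$ with $K_{l+1}\le2K_l$, and put
$$H_l=K_1\cdots K_l,\qquad\Lambda_l=H_{l-d-5}.$$
Fix $l_0\ge d+8$, and assume that $K_{l_0}$ exceeds a sufficiently large constant depending on $d$.

A *block* of level $l_0$, or *leaf*, is a set of nodes without edges. All its nodes are *terminals*, and all count as *local nodes*. A block of level $l>l_0$ consists of:

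- $N_l$ disjoint blocks of level $l-1$, its *children*;
- some new nodes, a subset of which are its terminals;
- its *own edges*, at most one for each ordered pair of distinct local nodes. Its local nodes are the new nodes and the terminals of its children.

A *hierarchical network* is a disjoint union of $J$ blocks of level $\ell$, called *roots*. Let $M_l$ be the number of leaves in a level-$l$ block, and let $S=JM_\ell$ be the total number of leaves. We assume:

> **(H)** $N_l\le(K_l-3)^d$. Every level-$l$ block has at most $K_l^{d+1}$ local nodes. Its own edges have capacity at most $w_l<\infty$ and satisfy $|\gamma_e|\le\Lambda_{l-1}/100$.

A potential is *tame* if its oscillation on each level-$l$ block, including all descendants, is at most $\Lambda_{l-1}/100$.

**Proposition 6.** Assume (H) and let $p\ge1$. The nodes can be identified with distinct points of $\mathbb Z^d$ in a cube of side $2H_\ell\lceil J^{1/d}\rceil$ so that the following holds. There are finitely supported measures $\mu,\nu$ in this cube, of equal mass $Z\ge\sum_ew_e$, and a number $T_0$. For every supply $\theta$ with a flow $j$, and every tame $f$, we have $\mu+\theta\ge0$ and
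$$T_0+\Psi_\theta(f)\le W_p^p(\mu+\theta,\nu)\le T_0+\gamma(j).\tag{3}$$
In addition, either one of the following can be arranged, with $C=C(d)$.

**(a)** $Z\le S\sum_{l=l_0+1}^{\ell}K_l^Cw_l/M_l$. The upper bound in (3) comes from a coupling moving mass by at most $H_\ell$. The lower bound also holds for the truncated cost $\min(|x-y|,H_\ell)^p$.

**(b)** $Z\le S\sum_{l=l_0+1}^{\ell}K_l^C\Lambda_lw_l/M_l$, and $W_p^p(\mu+\theta,\nu)\le2^pZ$.

*Proof.* **Step 1: placing the blocks.** Each level-$l$ block receives a closed cube of side $H_l$. Place the root cubes on a grid of period $2H_\ell$.

Within a level-$l$ block, use coordinates $[0,H_l]^d$. Number its local nodes $v=1,2,\dots$ and set $r_v=v\Lambda_{l+1}$. Then $0<r_v<H_{l-2}$, because
$$H_{l-2}/\Lambda_{l+1}\ge(2^{-d-3}K_l)^{d+2}>K_l^{d+1}.$$
Place each terminal $v$ of the block at $(0,r_v,\dots,r_v)$, and each other new node at $(r_v,\dots,r_v)$.

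For $l>l_0$, let $\Pi=H_{l-1}+H_{l-2}$. Give the children distinct cubes of the form
$$\prod_{i=1}^d\big[m_i\Pi+H_{l-2},\,(m_i+1)\Pi\big],\qquad m_i\in\{0,\dots,K_l-4\}.$$
These fit because $(K_l-3)\Pi\le H_l-H_{l-1}$. Their corners, and the terminals of the children, lie on the lattice $\Lambda_l\mathbb Z^d$.

**Step 2: wiring.** In a block of level $l>l_0$ we draw three kinds of objects. Each is a union of edges of $\Lambda_l\mathbb Z^d$.

*Nets.* The net $\Gamma_v$ of a local node $v$ consists of the points of $[\Lambda_l,H_l-\Lambda_l]^d$ with at least $d-1$ coordinates congruent to $r_v$ modulo $\Pi$. It is connected and avoids the children's cubes. Different nets are disjoint, because $2(d-1)>d$.

*Leads.* Join each terminal $v$ of the block to $\Gamma_v$ by one lattice edge in direction $\mathbf e_1$. From a terminal $v$ of a child, decrease coordinates $1,3,4,\dots,d$ in turn, each until it is congruent to $r_v$. This path stays in the child's period cell. Its second coordinate is constant, is congruent to no $r_u$, and differs between terminals of that child. Hence the leads are disjoint, and each meets the nets only at its endpoint on $\Gamma_v$.

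*Connectors.* For an own edge $(u,v)$, take a monotone lattice path from
$$(r_v,r_u,r_u,\dots,r_u)\in\Gamma_u\quad\text{to}\quad(r_v,r_u,r_v,\dots,r_v)\in\Gamma_v.$$
Its first two coordinates are constant, unequal, and determine $(u,v)$. Hence the connectors are disjoint, avoid the leads and the children's cubes, and meet the nets only at their endpoints.

Call the lattice edges drawn *segments of level $l$*, and call their endpoints and the nodes *vertices*. Make the drawing into a network as follows.

- Segments of nets and leads are used in both directions, with cost zero and capacity $K_l^{2d+2}w_l$.
- The connector of $e=(u,v)$ is directed from $u$ to $v$ and has capacity $w_e$. Its first segment has cost $\gamma_e$ and the others have cost zero.

Every flow lifts to this network with the same supply and cost. Extend a potential $f$ by giving it the value $f(v)$ on the net and lead of $v$, and on each connector into $v$ except at its first vertex. This preserves $\Psi_\theta(f)$ and the oscillation in each block.

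A level-$l$ block draws at most $2d(H_l/\Lambda_l+1)^d$ directed segments, and $H_l/\Lambda_l\le K_l^{d+5}$. So the total capacity satisfies the bound claimed for $Z$ in (a).

**Step 3: separation.** For two objects in the drawing, let $k$ be the lowest level of a block whose cube contains both. If they lie in different roots, put $k=\ell$; the following two claims are then immediate.

**(S1)** If $e$ is a segment with midpoint $m$ and length $|e|$, and $z$ is a vertex not on $e$, then $|z-m|\ge|e|/2+\Lambda_{k-1}/2$.

Suppose first that $e$ has level $k$. If $z$ is on the level-$k$ lattice, then $|z-m|\ge\Lambda_k$. Otherwise $z$ lies at depth at least $\Lambda_{k-1}$ inside a child's cube, and that cube is at distance at least $\Lambda_k/2$ from $m$. Suppose instead that $e$ lies in a child's cube. Then $|e|\le\Lambda_{k-1}$, and $z$ is at distance at least $\Lambda_k$ from that cube. This proves (S1).

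**(S2)** Two disjoint segments $e,e'$ are at distance at least $\Lambda_{k-1}$.

Indeed, two disjoint sets, each a level-$k$ segment or a child's cube, are at distance at least $\Lambda_k$. In the only remaining case, $e$ meets a child's cube perpendicularly at a terminal $t$, and $e'$ lies in that cube. Then $\operatorname{dist}(e,e')=\operatorname{dist}(t,e')\ge\Lambda_{k-1}$.

**Step 4: the measures, and part (a).** For each directed segment $e=(x_e,x_e')$, choose a point $y_e$ on it with
$$|x_e-y_e|^p-|x_e'-y_e|^p=\gamma_e.$$
As a function of position along the segment, the left side vanishes at the midpoint and has derivative at least 1, since $|e|\ge2$. So $y_e$ exists and lies within $|\gamma_e|$ of the midpoint. Summing over directed segments, put
$$\mu=\sum_ew_e\delta_{x_e'},\qquad\nu=\sum_ew_e\delta_{y_e},\qquad T_0=\sum_ew_e|x_e'-y_e|^p.$$

Given a lifted flow $j$, send mass $j_e$ from $x_e$ to $y_e$, and mass $w_e-j_e$ from $x_e'$ to $y_e$. This is a nonnegative measure with marginals $\mu+\theta$ and $\nu$, and its cost is $T_0+\gamma(j)$. This proves the upper bound and $\mu+\theta\ge0$.

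For the lower bound, note that $\theta$ has mass zero on each root. We may therefore normalize $f$ to have minimum zero on each root. We claim that for every vertex $z\notin\{x_e,x_e'\}$,
$$|z-y_e|-|x_e'-y_e|\ge|f(z)-f(x_e')|.\tag{4}$$
By (S1), the left side is at least $\Lambda_{k-1}/2-2|\gamma_e|\ge\Lambda_{k-1}/4$. By tameness, the right side is at most $\Lambda_{k-1}/100$.

We have $|z-y_e|\ge1$, and $s^p-t^p\ge s-t$ whenever $s\ge\max(t,1)$ and $t\ge 0$. So (4) shows that the minimum over vertices
$$g(y_e):=\min_z\{|z-y_e|^p-f(z)\}$$
is attained at an endpoint of $e$. Hence
$$g(y_e)=|x_e'-y_e|^p-f(x_e')-\big(f(x_e)-f(x_e')-\gamma_e\big)_+.$$
Every coupling therefore has cost at least
$$\int f\,d(\mu+\theta)+\int g\,d\nu=T_0+\Psi_\theta(f).$$
Inequality (4) also holds with $H_\ell$ in place of $|z-y_e|$, so the same argument applies to the truncated cost. This proves (a).

**Step 5: part (b).** Before Step 4, cut every directed segment into pieces of length 2. Give the pieces the same capacity as the segment and equal shares of its cost, and interpolate $f$ linearly. Flow costs and $\Psi_\theta(f)$ are unchanged. The total capacity at level $l$ is multiplied by $\Lambda_l/2$. The coupling in Step 4 now moves mass by at most 2.

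It remains to check (4). The slope of $f$ on each segment is at most $1/100$, and segments sharing an endpoint meet at angle $90^\circ$ or $180^\circ$. Together with (S2) and tameness, this shows that $f$ is $\frac1{50}$-Lipschitz on the drawing.

All vertices lie in $2\mathbb Z^d$. A vertex $z$ not on a given piece is therefore at distance $\rho\ge\sqrt5$ from its midpoint. The left side of (4) is at least $\rho-1-\frac2{50}$, and the right side is at most $(\rho+1)/50$. So (4) holds. ∎

## 4. Hiding the root state

Give each block a *state*. Given its state, a block generates the states of its children using fresh randomness. Given all states, the leaves emit independent observations, each with a law depending only on the state of that leaf.

Let $\eta_l$ be the largest total variation distance between the laws of the observations below a level-$l$ block under two values of its state.

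**Lemma 7.** We always have $\eta_l\le N_l\eta_{l-1}$. If $k\ge2$ and the joint law of the states of any $k-1$ children does not depend on the parent's state, then
$$\eta_l\le(2N_l\eta_{l-1})^k.$$

*Proof.* The first bound follows from convexity of total variation and its subadditivity over products.

For the second, write the law below child $c$ in state $s$ as $P_c+\Delta_{c,s}$. Here $P_c$ is the law in a fixed reference state, so $\|\Delta_{c,s}\|_1\le2\eta_{l-1}$. Expand
$$\mathbb E\bigotimes_c\big(P_c+\Delta_{c,s(c)}\big).$$
Terms with fewer than $k$ factors $\Delta$ do not depend on the parent's state. With $x=2N_l\eta_{l-1}$, this gives $\eta_l\le\sum_{i\ge k}x^i/i!$, which is at most $x^k$ if $x\le1$. For $x>1$ the claim is trivial. ∎

We use this lemma as follows. Our two priors give all $J$ roots the same state, which takes one of two values. The measure $Q$ is fixed. The measure $P$ depends on the state of a leaf only within a region reserved for that leaf, and these regions are disjoint.

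A Poisson process of intensity $2nP$ has independent restrictions to these regions, and we take those as the leaf observations. Its laws under the two priors are then within $J\eta_\ell$ in total variation. With probability at least $1/2$, independently of $P$, the process has at least $n$ points and yields an i.i.d. sample of size $n$. So the two laws of such a sample are within $2J\eta_\ell$. Thresholding an estimator gives the usual conclusion:

> **(T)** Suppose $J\eta_\ell\to0$. Suppose also that, with probability tending to one, a functional is at most $t_n$ under one prior and at least $t_n+\Delta_n$ under the other. Then its minimax risk is at least $\Delta_n/5$ for large $n$.

## 5. Proof of Theorem 1

By (1), only the lower bound is needed. Note that $d>2\alpha$ implies $d\ge3$.

### 5.1 The states

Take $l_0=m_0^{10}$ and $\ell=m_1^{10}$. The integer $m_0$ is a large constant depending on $d$, and
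$$m_1=\lceil\log_2(2\log n)\rceil.$$
Let $q_l$ be the least power of two that is at least $\lfloor l^{1/10}\rfloor^2$, so $q_l\le2l^{1/5}$. A level-$l$ block has a state in $\Sigma_l=\{0,\dots,q_l-1\}$.

For each $l>l_0$ we define sets $\Omega,I$ and maps $\psi_i:\Omega\to\Sigma_{l-1}$.

- **Sharing levels, $l=m^{10}$.** Identify $\Sigma_{l-1}$ with the field $\mathbb F_q$, where $q=q_{l-1}\ge(m-1)^2$. Since $q_l\le q^2$, we can assign to the states $s\in\Sigma_l$ distinct polynomials $g_s$ over $\mathbb F_q$ of degree at most 2 with zero constant term. Put
$$\Omega=\Sigma_l\times\mathbb F_q,\qquad I=\mathbb F_q,\qquad\psi_i(s,\xi)=\xi+g_s(i).$$
- **Other levels.** Put $\Omega=\Sigma_l=\Sigma_{l-1}$, let $I$ be a singleton, and let $\psi_i$ be the identity.

The levels of the second kind serve only to keep the total mass small.

Write $s(\omega)$ for the $\Sigma_l$-component of $\omega$. A block in state $s$ draws $\omega$ uniformly subject to $s(\omega)=s$. Its children of types $(i,x)$, defined below, receive state $\psi_i(\omega)$.

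At a sharing level, each child's state is uniform whatever $s$ is. Moreover, distinct polynomials of degree at most 2 agree at no more than two points. So for all $\omega,\omega'$,
$$\operatorname*{avg}_{i\in I}\mathbf 1\{\psi_i(\omega')=\psi_i(\omega)\}-\mathbf 1\{s(\omega')=s(\omega)\}\le\kappa_l,\tag{5}$$
where $\kappa_l=2/(m-1)^2$ if $l=m^{10}$, and $\kappa_l=0$ otherwise.

### 5.2 The network

Set $K_l=2^{\lceil\sqrt l\rceil}$ and $L_{l_0}=V_{l_0}=1$. For $l>l_0$, set
$$L_l=l^2,\qquad B_l=l^4,\qquad V_l=B_lV_{l-1}.$$

The terminals of a level-$l$ block form a port $\{0,\dots,L_l\}^{\Sigma_l}$. For $l>l_0$, its own edges form a switchboard. The input ports are the children's terminal sets, and the output port is its own terminal set. The switchboard data are
$$\phi_i(\omega)=\mathbf e_{\psi_i(\omega)},\qquad\phi_*(\omega)=\mathbf e_{s(\omega)},\qquad(L,L',B,V)=(L_{l-1},L_l,B_l,V_{l-1}).$$
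Let $N_l$ be the largest multiple of $|I||X|$ not exceeding $(K_l-3)^d$. Give every own edge the capacity
$$w_l=2M_l/V_{l-1}.$$

The switchboard dimension satisfies $R_l\le2q_l^2\le8l^{2/5}$. Hence $|I||X|$ and the port sizes are at most $\exp(O(l^{2/5}\log l))$, which is at most $K_l$ when $m_0$ is large. By (2), the costs are at most $\exp(O(l\log l))$ in absolute value, whereas $\log\Lambda_{l-1}\ge cl^{3/2}$. The constants in these estimates do not depend on $m_0$. So (H) holds for large $m_0$.

Next, $N_l\ge K_l^d(1-(3d+1)/K_l)$ and $\sum_l1/K_l<\infty$. Therefore
$$cH_\ell^d\le M_\ell\le H_\ell^d,\qquad H_\ell\le\exp(Cm_1^{15})=n^{o(1)}.\tag{6}$$

Apply Proposition 6(a). Since $V_{l-1}\ge2^{l-1-l_0}$,
$$S\le Z\le2S\sum_{l>l_0}K_l^C/V_{l-1}\le CS.\tag{7}$$
The first inequality already follows from the edges of level $l_0+1$.

### 5.3 The cost reveals the root state

For a level-$l$ block $b$ and $s\in\Sigma_l$, define a signed measure $O_b^s$ on its terminals by
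$$\langle f,O_b^s\rangle=\frac{M_l}{V_l}(\nabla f)_s,$$
where the slope is taken on those terminals. This measure has mass zero and $\ell^1$ norm at most $2M_l/V_l$. For a leaf it equals $\delta_{\mathbf e_s}-\delta_{\mathbf 0}$.

Write $s_b$ for the state of $b$. The supply of the network is
$$\theta=\sum_{\text{leaves }b}O_b^{s_b}-\sum_{\text{roots }b}O_b^0.$$
It depends only on the states of the leaves.

**Case 1: all roots have state 0.** For each non-leaf block $b$, put
$$\theta_b=\sum_{c\text{ child of }b}O_c^{s_c}-O_b^{s_b}.$$
These measures telescope to $\theta$. If $b$ has level $l$, then $\|\theta_b\|_1\le2w_l$. So Lemma 4 gives a flow for $\theta_b$ in the switchboard of $b$ that respects the capacities.

Let $\omega$ be the element drawn by $b$, and let $f$ be admissible. By Lemma 5 and (5),
$$\begin{aligned}
\frac{\langle f,\theta_b\rangle}{M_l}
&=\operatorname*{avg}_{i}\frac{(\nabla_if)_{\psi_i(\omega)}}{V_{l-1}}-\frac{(\nabla_*f)_{s(\omega)}}{B_lV_{l-1}}\\
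&\le\kappa_l+\frac{2R_lL_{l-1}}{B_l}+\frac{2R_l}{L_l}\\
&\le\kappa_l+32\,l^{-8/5}.
\end{aligned}$$
For large $m_0$, the last expression sums to at most $1/2$ over $l>l_0$. There are $S/M_l$ blocks of level $l$. Adding their flows gives a flow $j$ for $\theta$ with
$$\gamma(j)\le S/2.$$

**Case 2: all roots have state 1.** A flow for $\theta$ still exists. Use the same decomposition, with $O_b^0$ in place of $O_b^{s_b}$ at the roots.

Construct a potential $f$ from the top down. On the switchboard of a level-$l$ block that drew $\omega$, let $f$ be $f^\omega$ plus a constant. On the terminals of this block, $f$ has the form
$$y\mapsto\text{const}+V_l\,y_{s(\omega)}.$$
On the terminals of a child of type $(i,x)$, it has the form
$$y\mapsto\text{const}+V_{l-1}\,y_{\psi_i(\omega)}.$$
That child has state $\psi_i(\omega)$, so the constants can be chosen consistently.

The potential $f$ is admissible on every switchboard. Its largest oscillation $U_l$ on a level-$l$ block satisfies $U_{l_0}=1$ and
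$$U_l\le2R_lL_lV_l+2U_{l-1}.$$
Thus $U_l\le\exp(O(l\log l))$, and $f$ is tame for large $m_0$.

Each leaf contributes 1 to $\langle f,\theta\rangle$. Each root contributes 0, because on its terminals $f$ depends only on $y_1$, while $O_b^0$ measures the slope in $y_0$. Hence $\Psi_\theta(f)=S$.

Fix $m_0$ from now on. Proposition 6 gives, for every realization of the states,
$$W_p^p(\mu+\theta,\nu)\ \begin{cases}\le T_0+S/2&\text{if the roots have state }0,\\ \ge T_0+S&\text{if the roots have state }1.\end{cases}\tag{8}$$

### 5.4 The sample does not reveal the root state

Apply Lemma 7 with $k=2$ at the sharing levels, and use its first bound at the other levels. This gives
$$\eta_{(m+1)^{10}}\le\big(2H_{(m+1)^{10}}^d\,\eta_{m^{10}}\big)^2.$$
So $x_m=-\log\eta_{m^{10}}$ satisfies $x_{m+1}\ge2x_m-Cm^{15}$, and hence
$$2^{-m}x_m\ge2^{-m_0}x_{m_0}-C\sum_{i\ge m_0}i^{15}2^{-i}.$$
Consequently there is a constant $\eta_*>0$, independent of $n$, such that
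$$\eta_{l_0}\le\eta_*\quad\Longrightarrow\quad\eta_\ell\le\exp(-2^{m_1})\le n^{-2}.\tag{9}$$

Take $A=2/\eta_*$ and $J=\lceil An/M_\ell\rceil$. By (6), $An\le S\le2An$. Let
$$\tilde P=(\mu+\theta)/Z,\qquad\tilde Q=\nu/Z.$$
Changing the state of a leaf moves Poisson intensity $2n/Z$ from one of its terminals to another. Hence $\eta_{l_0}\le2n/Z\le\eta_*$, and (9) gives $J\eta_\ell\to0$.

By (6), the measures $\tilde P,\tilde Q$ lie in a cube of side at most $Cn^{1/d}$. Translate that cube to be centered at the origin.

### 5.5 Conclusion for $1\le p\le2$

Scale space by $h=cn^{-1/d}$ and translate, obtaining probability measures $P,Q$ on $[\frac14,\frac34]^d$. By (7) and (8), the values of $W_p^p(P,Q)$ under the two priors are separated by
$$h^p\,\frac S{2Z}\ge cn^{-p/d}.$$
Now apply (T).

### 5.6 Conclusion for $p>2$

As in [4], we translate one measure so that the cost becomes locally quadratic. Let $z_0=\mathbf e_1/2$ and
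$$g(u)=|z_0+u|^p-|z_0|^p-p|z_0|^{p-2}\langle z_0,u\rangle.$$
This function is convex and nonnegative, vanishes at 0, and is smooth near 0 with positive definite Hessian. Choose an invertible matrix $G$ with $g(Gu)=|u|^2+O(|u|^3)$.

Take $\tilde P,\tilde Q$ from the construction for exponent 2, and let $y_0=(\frac14,\dots,\frac14)$. Let $P$ and $Q$ be their images under
$$x\mapsto y_0+z_0+hGx\qquad\text{and}\qquad y\mapsto y_0+hGy,$$
respectively. For $h=cn^{-1/d}$ with $c$ small, both lie in $[0,1]^d$. Then
$$W_p^p(P,Q)=\lambda(P)+h^2T(P).$$
Here $\lambda(P)$ is a known affine function of the mean of $P$, with bounded coefficients. The quantity $T(P)$ is the optimal transport cost between $\tilde P$ and $\tilde Q$ for the cost function $h^{-2}g(hG(x-y))$.

By (6), $hH_\ell^3\to0$. So this cost function equals $|x-y|^2+o(1)$, uniformly for $|x-y|\le H_\ell$. It is at least $H_\ell^2-o(1)$ elsewhere, because $g$ increases along rays. By the additional assertions in Proposition 6(a), the values of $T(P)$ under the two priors are separated by $S/(2Z)-o(1)\ge c$.

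By (T), the minimax risk for $h^2T(P)$ is at least $cn^{-2/d}$. The sample mean estimates $\lambda(P)$ with error $O(n^{-1/2})$, which is $o(n^{-2/d})$ since $d>4$. The lower bound for $W_p^p$ follows. ∎

## 6. Proof of Theorem 2

Niles-Weed and Berthet [13, Theorem 1] show that, for $d\ge3$, densities in a ball of the Besov space $B^\beta_{1,\infty}$ that are bounded away from zero can be estimated in $W_1$ at rate $n^{-(\beta+1)/(2\beta+d)}$. Our class lies in such a ball, so the triangle inequality gives the upper bound.

For the lower bound, take the measures $P,Q$ of Section 5.5 with $p=1$, built for the sample size $n'=\lceil n^{d/(2\beta+d)}\rceil$. Their scale is $h\asymp n^{-1/(2\beta+d)}$, and the two priors separate $W_1(P,Q)$ by $ch$.

Let $\rho$ be a fixed smooth probability density on the unit ball, rescaled to radius $\delta h$. Convolving both measures with $\rho$ changes $W_1$ by at most $2\delta h$. Fix $\delta<1/2$ small enough that a separation of order $h$ remains. Let $\mathcal U$ be the uniform law on $[0,1]^d$, put $\tau=c_1h^\beta$, and define
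$$P'=(1-\tau)\,\mathcal U+\tau\,P*\rho,\qquad Q'=(1-\tau)\,\mathcal U+\tau\,Q*\rho.$$
These densities are at least $1/2$, and their Sobolev norms are at most $1+C\tau h^{-\beta}$. So they belong to the class when $c_1$ is small. By Kantorovich duality,
$$W_1(P',Q')=\tau\,W_1(P*\rho,Q*\rho).$$
Thus the two priors separate $W_1(P',Q')$ by $c\tau h$.

Reserve for each leaf the balls of radius $\delta h$ around its terminals. These balls are disjoint, because distinct nodes are at distance at least $h$. Since $1/Z\le Ch^d$, changing the state of a leaf changes the density of $P'$ by at most $C\tau$, on a set of volume at most $Ch^d$.

The squared Hellinger distance between Poisson processes with intensities $\lambda,\lambda'$ is at most $\int(\sqrt\lambda-\sqrt{\lambda'})^2$. Since our densities are at least $1/2$,
$$\eta_{l_0}^2\le Cn\tau^2h^d\le Cc_1^2.$$
For small $c_1$, (9) applies with $n'$ in place of $n$ and gives $J\eta_\ell\to0$. By (T), the risk is at least $ch^{\beta+1}$. ∎

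## 7. Proof of Theorem 3

To pass from $W_p^p$ to $W_p$, the transport cost itself must be small, so we use Proposition 6(b). We give each block two states and two terminals. Each level will lose an absolute constant factor, while the order $k$ of the secret sharing can be arbitrarily large.

### 7.1 The states and the network

Fix $k\ge2$ and a finite field $\mathbb F$ of characteristic 2 with $|\mathbb F|\ge4k$. States are signs $\sigma\in\{\pm1\}$. Let $\Omega$ consist of the pairs $\omega=(\sigma,\xi)$, where $\xi$ is a polynomial over $\mathbb F$ of degree less than $k$. Put
$$g_\omega(x)=\xi(x)+\mathbf 1\{\sigma=-1\}\,x^k.$$
Let $I$ consist of the pairs $(x,\chi)$, where $x\in\mathbb F$ and $\chi:\mathbb F\to\{\pm1\}$ is an additive character. Define
$$\phi_{(x,\chi)}(\omega)=\chi(g_\omega(x)),\qquad\phi_*(\omega)=\sigma.$$
By orthogonality of characters, for $\omega\ne\omega'$,
$$\operatorname*{avg}_i\phi_i(\omega)\phi_i(\omega')=\frac{|\{x:g_\omega(x)=g_{\omega'}(x)\}|}{|\mathbb F|}\le\frac14.\tag{10}$$

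A block in state $\sigma$ draws $\xi$ uniformly and gives state $\phi_i(\omega)$ to its children of types $(i,\cdot)$. The values of $g_\omega$ at any $k$ distinct points are independent and uniform. So Lemma 7 applies with this $k$.

Take the following parameters:

- $a=a'=L=1$, so that $R=|I|+1$, and $B=64R$;
- $K_l=K$ for all $l$, where $K$ is a sufficiently large multiple of $B$;
- $L'=2K/B$ and $l_0=d+8$;
- $N_l=N$, the largest multiple of $|I||X|=2K|I|B^{|I|}$ not exceeding $(K-3)^d$.

For large $K$, both errors in Lemma 5 are at most $1/32$, and $N\ge K^d/2$. Put
$$D=\ell-l_0,\qquad V_l=K^{l-l_0},\qquad Y_l=\Big(\frac N{8K}\Big)^{l-l_0},$$
so that $Y_lV_l=8^{-(l-l_0)}M_l$.

Every block has two terminals $o,t$, which serve as nodes $0,1$ of an input port of its parent. A leaf in state $\sigma$ has supply $\sigma(\delta_t-\delta_o)$. There are no other supplies.

A block of level $l>l_0$ contains a switchboard with unit $V_{l-1}$, whose capacities are infinite for now. The ends $0$ and $L'$ of its output port are called $o$ and $o'$. The terminal $t$ is one further node. It is joined to $o'$ in both directions by edges of cost zero and capacity $Y_l$.

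### 7.2 Each block behaves like a large leaf

Fix all states. For a given block, let $E(v)$ be the maximum of its dual objective, including its descendants, subject to $f(t)-f(o)=v$.

**Lemma 8.** A level-$l$ block in state $\sigma$ satisfies $E(v)=E(0)+\sigma Y_lv$ for $|v|\le V_l$.

*Proof.* This is clear for leaves. Let $l>l_0$. Admissibility forces the terminal difference $v_c$ of each child $c$ to satisfy $|v_c|\le V_{l-1}$. Let $\sigma_c$ be the state of $c$, and define
$$G(u)=\max\Big\{\operatorname*{avg}_c\frac{\sigma_cv_c}{V_{l-1}}:\ f\text{ admissible},\ f(o')-f(o)=u\Big\}.$$
This is a concave function on $[-2V_l,2V_l]$. By the induction hypothesis and the identity $NY_{l-1}V_{l-1}=8Y_lV_l$,
$$E(v)=\text{const}+Y_l\max_u\big\{8V_lG(u)-|u-v|\big\}.\tag{11}$$

Take $\sigma=1$; the other case is symmetric. If the block drew $\omega$, the potential $f^\omega$ shows that $G(2V_l)=1$.

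If $u=V_l$, then $\nabla_*f/(BV_{l-1})=1/2$. The measure $\pi$ from Lemma 5 then satisfies $\mathbb E_\pi\phi_*\le\frac12+\frac1{32}$, so it gives mass at least $15/64$ to $\{\phi_*=-1\}$. By (10) and Lemma 5,
$$G(V_l)\le1-\frac34\cdot\frac{15}{64}+\frac1{32}\le\frac78.$$

By concavity, $8V_lG$ has slope at least 1 on $[-2V_l,V_l]$. So the maximum in (11) may be restricted to $u\ge V_l$. For such $u$ and for $|v|\le V_l$, we have $|u-v|=u-v$. The claim follows. ∎

In each root, add edges $(t,o)$ and $(o,t)$ of infinite capacity, with costs $\zeta V_\ell$ and $-\zeta V_\ell$, where $\zeta\in\{\pm1\}$ is fixed. They force $f(t)-f(o)=\zeta V_\ell$. The optimal value of a root in state $\sigma$ is therefore
$$E(0)+\zeta\sigma\,8^{-D}M_\ell.$$
The law of $E(0)$ does not depend on $\zeta$. We can thus choose $\zeta$ so that the expected optimal values in the two states differ by at least $2\cdot8^{-D}M_\ell$.

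### 7.3 Realization

We first make the capacities finite. Take an optimal flow. The net flow entering a level-$l$ block at $t$ is at most $Y_l$ in absolute value. The opposite amount enters at $o$, because the supplies in the block sum to zero. Hence the supply routed by a level-$l$ switchboard has $\ell^1$ norm at most
$$2NY_{l-1}+2Y_l\le4NY_{l-1}.$$
By Lemma 4, and by cancelling opposite flows on the two root edges, we may replace all infinite capacities at level $l$ by $w_l=2NY_{l-1}$ without changing any optimal value. An optimal potential for the original capacities remains optimal.

By (2), level-$l$ costs are at most $4RV_l$ in absolute value. The block oscillations of this optimal potential satisfy $U_{l_0}\le1$ and
$$U_l\le(4R+1)V_l+2U_{l-1},$$
so $U_l\le10RV_l$. Since $\Lambda_{l-1}=K^2V_l$, for large $K$ condition (H) holds and the potential is tame.

Proposition 6(b) now shows that $W_p^p(\mu+\theta,\nu)-T_0$ equals the sum of the optimal values of the $J$ roots. Since $\Lambda_lw_l\le C8^{-(l-l_0)}M_l$, we also have $S\le Z\le CS$. For the same reason, each root's optimal value is at most $\sum_e w_e|\gamma_e|\le CM_\ell$ in absolute value, where the sum runs over the edges of that root. These constants depend on $k$, but not on $D$.

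### 7.4 Conclusion

Take
$$D=\Big\lceil\frac{\log(2\log n)}{\log k}\Big\rceil,\qquad J=\lceil An/M_\ell\rceil,$$
with $A$ a large constant. Then $M_\ell=n^{o(1)}$ and $J=n^{1-o(1)}$. Let $\tilde P=(\mu+\theta)/Z$ and $\tilde Q=\nu/Z$.

Changing the state of a leaf moves Poisson intensity $4n/Z$, so $\eta_{l_0}\le4/A$. By Lemma 7, the numbers $y_l=(2N)^2\eta_l$ satisfy $y_l\le y_{l-1}^k$. Choose $A$ so that $y_{l_0}\le e^{-1}$. Then $\eta_\ell\le\exp(-k^D)\le n^{-2}$, so $J\eta_\ell\to0$.

The expectations of $W_p^p(\tilde P,\tilde Q)$ under the two priors differ by at least $c8^{-D}$. The roots are independent, so the standard deviations are $O(J^{-1/2})=o(8^{-D})$. Moreover, $W_p(\tilde P,\tilde Q)\le2$, and $x\mapsto x^p$ is Lipschitz on $[0,2]$. By Chebyshev's inequality, the two priors therefore separate $W_p(\tilde P,\tilde Q)$ by $c8^{-D}$ with probability tending to one.

Since $N\ge K^d/2$, we have $H_\ell^d\le C2^DM_\ell$. So the measures lie in a cube of side at most $C(2^Dn)^{1/d}$. Rescaling to $[0,1]^d$ and applying (T) gives
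$$\mathcal R_n(W_p)\ge c\,16^{-D}n^{-1/d}\ge c\,n^{-1/d}(\log n)^{-\log16/\log k}.$$
Choose $k$ with $\log16/\log k\le\varepsilon$. ∎

## References

1. S. Singh, B. K. Sriperumbudur and B. Póczos. Minimax estimation of quadratic Fourier functionals. arXiv:1803.11451.
2. R. M. Dudley. The speed of mean Glivenko–Cantelli convergence. *Ann. Math. Statist.* 40 (1969).
3. L. Chizat, P. Roussillon, F. Léger, F.-X. Vialard and G. Peyré. Faster Wasserstein distance estimation with the Sinkhorn divergence. *NeurIPS* (2020).
4. T. Manole and J. Niles-Weed. Sharp convergence rates for empirical optimal transport with smooth costs. *Ann. Appl. Probab.* 34 (2024). arXiv:2106.13181.
5. S. Hundrieser, T. Staudt and A. Munk. Empirical optimal transport between different measures adapts to lower complexity. *Ann. Inst. Henri Poincaré Probab. Stat.* 60 (2024). arXiv:2202.10434.
6. N. Fournier and A. Guillin. On the rate of convergence in Wasserstein distance of the empirical measure. *Probab. Theory Related Fields* 162 (2015).
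7. J. Niles-Weed and P. Rigollet. Estimation of Wasserstein distances in the spiked transport model. *Bernoulli* 28 (2022). arXiv:1909.07513.
8. T. Liang. On the minimax optimality of estimating the Wasserstein metric. arXiv:1908.10324.
9. K. Kato and B. Wang. Minimax rates for estimating optimal transport distances with vanishing separation. arXiv:2611.37713.
10. J. Jiao, Y. Han and T. Weissman. Minimax estimation of the $L_1$ distance. *IEEE Trans. Inform. Theory* 64 (2018). arXiv:1705.00807.
11. A. Shamir. How to share a secret. *Comm. ACM* 22 (1979).
12. E. Mossel and Y. Peres. Information flow on trees. *Ann. Appl. Probab.* 13 (2003).
13. J. Niles-Weed and Q. Berthet. Minimax estimation of smooth densities in Wasserstein distance. *Ann. Statist.* 50 (2022). arXiv:1902.01778.
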